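\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\p}{\mathsf p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}

\begin{document}

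\title[Gaussian images of arbitrary sets]{Exact asymptotics for Gaussian images of arbitrary sets, with applications to empirical processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an $n\times p$ standard Gaussian matrix and $T$ a subset of the unit sphere of $\R^p$. The inequalities of Chevet and Gordon, and Han's bound for the quadratic empirical process, control the image $GT$ through Gaussian widths. They are sharp for some sets and not for others.

We determine the distance from $GT$ to an arbitrary target $A\subset\R^n$, up to an error $o(\sqrt{n+p})$. Neither set needs convexity, symmetry or product structure. The formula compares two measures on $[0,1]$: a width profile, which depends only on $T$, and a cost profile, which depends only on $A$. They are tested against reciprocals of concave functions, and constant test functions give back Gordon's inequality.

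As consequences we obtain the leading order of $\sup_{t\in T}F(Gt)$ for every Lipschitz $F$, a Parisi-type formula for Gaussian empirical processes with any Lipschitz loss, and the exact value of the quadratic process over any index set in the proportional regime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}

\subsection{An exact formula for the Gaussian image of a set}
Let $G\in\R^{n\times p}$ be a standard Gaussian matrix with rows $Z_1,\dots,Z_n$, put $G_n\equiv G/\sqrt n$, and let $T$ be a nonempty compact subset of the unit sphere $\partial B_p$. This paper computes the leading order of
\begin{equation}\label{eq:problem}
\sup_{t\in T}F(Gt)
\end{equation}
for every Lipschitz function $F:\R^n\to\R$. The choices $F(y)=\pm\|y\|$ give the quadratic empirical process, and $F(y)=\pm\sup_{s\in S}\ip sy$ give the two sides of the Chevet--Gordon inequality. Sums $F(y)=\sum_if(y_i)$ give general empirical processes and perceptron models.

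The classical bounds for \eqref{eq:problem} use the Gaussian width $w(T)\equiv\E\sup_{t\in T}\ip ht$, where $h\sim\mathcal N(0,I_p)$; see \cite{Gor88,Ver18}. For the quadratic process, Han \cite{Han22} proved a bound with optimal constants. On the sphere it reads
\begin{equation}\label{eq:han}
\E\sup_{t\in T}\big|\|G_nt\|^2-1\big|\le\frac{2w(T)}{\sqrt n}+\frac{w(T)^2}{n}+\text{lower order terms}.
\end{equation}
As noted there, such a bound cannot be expected to be exact for all sets: already for the cube one meets a spin glass problem.

Exact values are now known for several structured sets. Ellipsoids are studied in \cite{BCSvH24,Sto26}. Perceptron models on the cube and the sphere are solved in \cite{OAI26a,OAI26b,CM26}, the Hopfield model in \cite{ABC26}, and non-convex spin glasses with product structure in \cite{CIM26,BM26,CHI26}. To our knowledge, the formulas that go beyond Gordon's bound all rely on product structure or symmetry.

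We assume only a bound on the size of the problem. For a large parameter $N$,
\begin{equation}\label{eq:size}
n\le N,\quad\text{and $T$ has a $\delta$-net of size at most $(3/\delta)^N$ for all $\delta\in(0,1]$.}
\end{equation}
This holds for every $T$ with $N=n\vee p$. It also allows $p\gg N$, for instance when $\log|T|\le N$.

Since $F$ is determined by its level sets, the basic quantity is the distance between $GT$ and a set $A\subset\R^n$. We describe each of the two sets by a family of measures on $[0,1]$.

\begin{definition}\label{def:profiles}
(1) A measure $D=\sum_{j=1}^la_j^2\delta_{\gamma_j}$, with $a_j\ge0$ and $0\le\gamma_1\le\dots\le\gamma_l\le1$, is a \emph{width profile} of $T$ if some probability space carries a filtration $(\F_j)_{j\le l}$, a random point $t\in T$, and vectors $h_j,m_j$ with the following properties. The vector $h_j\sim\mathcal N(0,I_p)$ is $\F_j$-measurable and independent of $\F_{j-1}$. The vector $m_j\in B_p$ is $\F_{j-1}$-measurable. With probability at least $1/2$,
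\[
\ip{h_j}t\ge a_j\quad\text{and}\quad\|t-m_j\|^2\le1-\gamma_j\qquad\text{for all }j.
\]

(2) A finite measure $E$ on $[0,1]$ is a \emph{cost profile} of $A$ if some filtered probability space carries a Brownian motion $W$ in $\R^n$, a right-continuous adapted process $\hat U$, and a random point $y\in A$ such that, with $U\equiv y-W_1$ and with probability at least $1/2$,
\[
\|U\|^2\le E([0,1])\quad\text{and}\quad\|U-\hat U_q\|^2\le E((q,1])\qquad\text{for all }q\in[0,1).
\]
We write $\mathscr D(T)$ and $\mathscr E(A)$ for the two families.
\end{definition}

The points $t$ and $y$ may depend on all the randomness. Thus $a_j$ is the width that $t$ still collects after a fraction $\gamma_j$ of it has been committed. Likewise, $E$ records when one has to commit to the displacement that moves a Gaussian vector into $A$.

Let $\mathscr L$ be the set of concave non-increasing functions $\lambda:[0,1]\to(0,\infty)$, and put
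\begin{equation}\label{eq:Delta}
\Delta(T,A)\equiv\inf_{D\in\mathscr D(T),\,E\in\mathscr E(A)}\ \sup_{\lambda\in\mathscr L}\bigg\{\int\frac{dE}{1+\lambda}-\int\frac{dD}{\lambda}\bigg\}\ \ge 0.
\end{equation}

\begin{theorem}\label{thm:dist}
For each $R\ge1$ there is a sequence $\epsilon_N\to0$ such that, for all $n,p,T$ satisfying \eqref{eq:size} and all nonempty compact $A\subset B_n(R\sqrt N)$,
\[
\big|\E\dist^2(GT,A)-\Delta(T,A)\big|\le\epsilon_NN.
\]
\end{theorem}

The distance is a $1$-Lipschitz function of $G$. Hence, with probability at least $1-2e^{-x}$,
\[
\big|\dist(GT,A)-\Delta(T,A)^{1/2}\big|\le\sqrt{\epsilon_NN}+1+\sqrt{2x}.
\]
In particular, $GT$ comes within $o(\sqrt N)$ of $A$ as soon as $\int dE/\lambda\le\int dD/\lambda$ for some pair of profiles and all $\lambda\in\mathscr L$.

\begin{remark}\label{rem:constant}
Write $|D|$ for the total mass of $D$. On the event in Definition \ref{def:profiles}, the standard Gaussian vector $|D|^{-1/2}\sum_ja_jh_j$ has inner product at least $|D|^{1/2}$ with $t$. So $|D|^{1/2}\le w(T)+2$. Similarly $|E|^{1/2}\ge\E\dist(W_1,A)-2$. Restricting \eqref{eq:Delta} to constant $\lambda$ gives $(|E|^{1/2}-|D|^{1/2})_+^2$, and thus the Gordon-type bound $\E\dist(W_1,A)-w(T)$ for the distance. The non-constant test functions account for everything that this bound misses.
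\end{remark}

\subsection{An extension: arbitrary Lipschitz functionals}
Fix a universal constant $R_0$ such that \eqref{eq:size} implies $GT\subset B_n(R_0\sqrt N)$ with probability at least $1-e^{-N}$; see \eqref{eq:dudley}.

\begin{theorem}\label{thm:lip}
Assume \eqref{eq:size}. Let $F:\R^n\to\R$ be $1$-Lipschitz and $A_z\equiv\{y\in B_n(R_0\sqrt N):F(y)\ge z\}$. Then, uniformly in $T$ and $F$,
\[
\E\sup_{t\in T}F(Gt)=\sup_{z:\,A_z\ne\emptyset}\big\{z-\Delta(T,A_z)^{1/2}\big\}+o(\sqrt N).
\]
\end{theorem}

This determines both $\sup_{t\in T}\sup_{s\in S}\ip s{Gt}$ and $\inf_{t\in T}\sup_{s\in S}\ip s{Gt}$ for arbitrary $S\subset B_n$. It also shows that, to leading order, every Lipschitz problem \eqref{eq:problem} sees $T$ only through $\mathscr D(T)$.

\begin{remark}
Our proof gives no useful rate for $\epsilon_N$. The error is measured against $N$, so the results are informative when $w(T)^2$ is comparable to $N$. Unlike \eqref{eq:han}, they do not resolve the smaller deviations that occur when $w(T)^2=o(N)$.
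\end{remark}

\subsection{Organization}
Section \ref{sec:app} contains two applications to empirical processes. Section \ref{sec:outline} states a formula for a finite model and outlines its proof, which occupies Sections \ref{sec:gibbs} and \ref{sec:interp}. Theorems \ref{thm:dist} and \ref{thm:lip} are deduced in Section \ref{sec:main}, and the applications in Section \ref{sec:rest}.

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $B_n(r)$ for the centered ball of radius $r$ in $\R^n$, and $B_n\equiv B_n(1)$. Filtrations in continuous time satisfy the usual conditions, and $\E_q\equiv\E[\,\cdot\,|\F_q]$. Relative entropy is denoted by $\KL$, and $\dev X\equiv\E|X-\E X|$. Unmarked integrals are over $[0,1]$. For a square integrable random vector $U$, put $U_q\equiv\E_qU$ and define a measure $E_U$ on $[0,1]$ by
\[
|E_U|=\E\|U\|^2,\qquad E_U((q,1])=\E\|U-U_q\|^2\quad(0\le q<1).
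\]

\section{Applications}\label{sec:app}

\subsection{Application I: empirical processes with a general loss}
When $F$ is a sum over coordinates, the cost profiles reduce to a scalar problem. For $f:\R\to\R$ and $\lambda\in\mathscr L$, let
\begin{equation}\label{eq:Pf}
\mathsf P_f(\lambda)\equiv\sup\bigg\{\E f(W_1+U)-\frac12\int\frac{dE_U}{\lambda}\bigg\}.
\end{equation}
The supremum is over filtered spaces carrying a scalar Brownian motion $W$ and a real $U\in L^2$. Put
\[
\mathsf V_f(T)\equiv\sup_{D\in\mathscr D(T)}\inf_{\lambda\in\mathscr L}\bigg\{\mathsf P_f(\lambda)+\frac1{2n}\int\frac{dD}{\lambda}\bigg\}.
\]

\begin{theorem}\label{thm:emp}
Fix $R\ge1$, and let $f$ be Lipschitz or $f(y)=\pm y^2$. Uniformly over all $T$ satisfying \eqref{eq:size} with $N\le Rn$, as $n\to\infty$,
\[
\E\sup_{t\in T}\frac1n\sum_{i=1}^nf(\ip{Z_i}t)=\mathsf V_f(T)+o(1).
\]
\end{theorem}

Formally inserting $D=p\,dq$ gives the Parisi functional for the whole sphere, as written in \cite[Remark 1]{MZ24}. So a general set behaves like a sphere whose dimension varies with the scale $q$.

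\subsection{Application II: the quadratic process}
For $f(y)=\pm y^2$ the problem \eqref{eq:Pf} can be solved. Let
\[
\mathsf Q_\pm(T)\equiv\sup_{D\in\mathscr D(T)}\inf_{\lambda}\bigg\{\int\frac{\lambda(q)}{1\mp\lambda(q)}\,dq+\frac1n\int\frac{dD}\lambda\bigg\},
\]
where $\lambda\in\mathscr L$, and $\lambda(0)<1$ in the case of $\mathsf Q_+$.

\begin{theorem}\label{thm:quad}
Fix $R\ge1$. The following hold uniformly as $n\to\infty$.
\begin{enumerate}
\item If $T\subset\partial B_p$ satisfies \eqref{eq:size} with $N\le Rn$, then
\[
\E\sup_{t\in T}\pm\big(\|G_nt\|^2-1\big)=\mathsf Q_\pm(T)+o(1).
\]
\item Let $T\subset B_p$ be compact, $T\not\subset\{0\}$ and $p\le Rn$. With $T_r\equiv\{t/\|t\|:t\in T,\|t\|\ge r\}$,
\[
\E\sup_{t\in T}\big|\|G_nt\|^2-\|t\|^2\big|=\sup_{r>0:\,T_r\neq\emptyset}r^2\,\mathsf Q_+(T_r)+o(1).
\]
\end{enumerate}
\end{theorem}

Constant $\lambda$ in $\mathsf Q_+$ give $2\sqrt{|D|/n}+|D|/n$. By Remark \ref{rem:constant}, this recovers \eqref{eq:han}. Part (2) also shows that the two-sided process is governed by its upper side for every set.

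\section{Proof outline}\label{sec:outline}

\subsection{Technical tools}
We use It\^o calculus, Gaussian concentration, Sion's min-max theorem \cite{Sio58}, and the following two results.

\begin{lemma}[\cite{BGL14}]\label{lem:BE}
Let $X$ have density $e^{-V}$ on a convex subset of $\R^d$, with $\nabla^2V\succeq cI$. If $O$ is $1$-Lipschitz, then $\E e^{a(O(X)-\E O(X))}\le e^{a^2/2c}$ for all $a\in\R$.
\end{lemma}

\begin{lemma}[\cite{Leo12}]\label{lem:follmer}
Let $W$ be a Brownian motion in a filtration under $\Prob$, and let $\KL(\Prob'\|\Prob)<\infty$. Then $W=W'+\int_0^\cdot b$, where $W'$ is a $\Prob'$-Brownian motion in the same filtration and $\E'\int\|b\|^2\le2\KL(\Prob'\|\Prob)$.
\end{lemma}

Under \eqref{eq:size}, the inequalities of Dudley and Chevet \cite{Ver18} give, for any standard Gaussian matrix $G$ with $p$ columns and at most $N$ rows,
\begin{equation}\label{eq:dudley}
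\E\sup_{t,t'\in T,\ \|t-t'\|\le\delta}\|G(t-t')\|^2\lesssim\delta N\quad(0<\delta\le2),\qquad\E\sup_{t\in T}\|Gt\|^2\lesssim N.
\end{equation}

\subsection{Further notation and definitions}
Fix $\eta\in(0,1/2]$ and $R\ge1$, and let $n\le N$. Let $\Omega$ be a finite set with $\log|\Omega|\le RN$. To each $\omega\in\Omega$ attach vectors $t=t(\omega)\in\partial B_p$ and $s=s(\omega)\in B_n(R\sqrt N)$. We study
\[
\mathsf Z\equiv\sum_{\omega\in\Omega}\exp\Big(-\frac{\|s-Gt\|^2}{2\eta}\Big).
\]

Fix also an integer $k\ge2$ and $\theta\in(0,1)$. In Sections \ref{sec:outline}--\ref{sec:main}, $C_0$ denotes constants depending on $(\eta,R)$, $C_1$ constants depending on $(\eta,R,k)$, and $C,c$ positive constants depending on $(\eta,R,k,\theta)$. Terms $o(\cdot)$ refer to $N\to\infty$ with these four parameters fixed, and are uniform in $n,p,\Omega,t,s$.

Let $\mathscr Z$ be the set of non-decreasing $\zeta:[0,1]\to[0,1]$. For $\zeta\in\mathscr Z$ and $v\in[0,1]$, put
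\[
\ell(q)\equiv\int_q^1\zeta,\qquad\kappa\equiv\frac1{\eta+\ell},\qquad\kappa_v\equiv\frac1{\eta+v\ell}=\frac{\kappa}{(1-v)\eta\kappa+v}.
\]
Since $\kappa'=\zeta\kappa^2$, the function $\kappa$ determines $\zeta$. Choose a finite $\theta$-net of $\mathscr Z$ in $L^1$, made of smooth functions with $\zeta'>0$, $0<\zeta(0)\le\theta$ and $\zeta(1)=1$. Let $\mathscr K$ be the convex hull of the corresponding functions $\kappa$. The condition $\zeta'>0$ reads $\kappa''>2\kappa'^2/\kappa$, which is preserved by convex combinations. So every $\kappa\in\mathscr K$ comes from a smooth $\zeta\in\mathscr Z$ with
\begin{equation}\label{eq:zeta}
c\le\zeta'\le C,\qquad c\le\zeta(0)\le C_0\theta,\qquad\zeta(1)=1.
\end{equation}
Let $\mu$ be the probability measure on $[0,1]$ with distribution function $\zeta$. Its only atom is at $0$.

Let $\mathcal I_i\equiv[q_i,q_i+1/k)$ with $q_i\equiv(i-1)/k$ for $1\le i\le k$, the last interval being closed. Let $\mathscr A$ be the set of functions $\alpha$ that are constant on each $\mathcal I_i$ and satisfy $\alpha\ge k^{-1/2}$ and $\int\alpha^2\le k$.

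A \emph{system} is a filtered probability space carrying a Brownian motion $(W,Y)$ in $\R^n\times\R^p$, a random $\omega\in\Omega$, and square integrable progressive \emph{predictions} $\hat U_q\in\R^n$, $\hat m_q\in B_p$. The point $\omega$ need not be $\F_1$-measurable. Let $\nu_1$ be its conditional law given $\F_1$. With $U\equiv s-\sqrt vW_1$, put
\begin{align}\label{eq:L}
L(\kappa,\alpha)\equiv{}&-\log\nu_1(\omega)-\frac{\kappa_v(0)}2\|U\|^2-\frac12\int\kappa_v'\|U-\hat U_q\|^2dq+\sqrt{vN}\Big\langle t,\int\kappa\alpha\,dY\Big\rangle\nonumber\\
&-\frac{vN}2\int\alpha^2\kappa^2\Big[\ell+\zeta\cdot\big(q-1+\|t-\hat m_q\|^2\big)\Big]dq .
\end{align}
Finally, let
\[
\mathsf L\equiv\max_{\alpha\in\mathscr A}\min_{\kappa\in\mathscr K}L(\kappa,\alpha),\qquad V_v(s)\equiv\sup\E[\chi\mathsf L].
\]
The supremum is over all systems and all random variables $0\le\chi\le5$ with $\E\chi=1$.

\begin{theorem}\label{thm:finite}
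$\big|\E\log\mathsf Z-V_1(s)\big|\le\big(C_0k^{-1/2}+C_1\theta^{1/2}\big)N+o(N)$.
\end{theorem}

\subsection{Proof outline for Theorem \ref{thm:finite}}
At $v=0$, $V_0$ is a log-partition function. We exchange the Brownian motions for the matrix in small portions, by showing that
\[
V_{v_0}(s)\approx\E V_{v_0-\tau}(s-\sqrt\tau Gt).
\]
Each step is an interpolation in the spirit of \cite{Gue03,Mou21,CM26}. Its derivative is small at a max-min point, provided that certain overlaps concentrate. Three points make this work.

First, Aronow and Lopatto \cite{AL26} observed for the Sherrington--Kirkpatrick model that the Gaussian fields are log-concave conditionally on the spin. In \cite{AL26,BM26} the conditioning is then removed by a transitive symmetry. We have no symmetry. Instead we prescribe the law of $\omega$, and cut it into pieces on which the conditioning is harmless for all parameters at once (Proposition \ref{prop:pure}).

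Second, our exponent is not linear in $G$. We can prove log-concavity only for small $\tau$, through a Hardy-type identity (Lemma \ref{lem:logconcave}). We therefore take many short steps. After each one we select a new piece, which depends on the matrices revealed so far.

Third, this restart loses nothing because the problem is convex in $\kappa$. One system that satisfies the first order conditions is then good for all $\kappa$ simultaneously (Proposition \ref{prop:realize}).

The stochastic control representation that we use comes from \cite{AC15,JT16}, and its martingale form from \cite{Mou23}. The coordinate $\kappa$ appears in \cite{MZ24}. That paper and \cite{HSS26} describe algorithmic thresholds by control problems with related budget constraints.

\section{Gibbs systems and their concentration}\label{sec:gibbs}

Let $M\equiv\lceil256/\eta^4\rceil$ and $\tau_1\equiv1/M$. In this section and the next, $v_0\in\{\tau_1,2\tau_1,\dots,1\}$ is fixed, and for $\tau\in[0,\tau_1]$,
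\[
v\equiv v_0-\tau,\qquad\tilde s\equiv s-\sqrt\tau Gt,\qquad\xi(q)\equiv\int_0^q\alpha^2\kappa^2,\qquad\p\equiv(\tau,\kappa,\alpha).
\]
A \emph{$\tau$-system} is a system in which the standard Gaussian matrix $G$ is $\F_0$-measurable, and $L$ is computed with $\tilde s$ in place of $s$. Since $\log|\Omega|\le RN$, the variables $\max_\omega\|Gt\|$, $\sup_q\|W_q\|$ and $\max_\omega\sup_q|\ip t{Y_q}|$ have $L^8$ norms at most $C_0\sqrt N$. We use this without comment.

\subsection{The Gibbs system}
Let $\psi:\Omega\to[-\infty,\infty)$ be not identically $-\infty$, and put
\[
\mathsf H(\omega;x,x')\equiv-\frac{\|\tilde s-x\|^2}{2\eta}+\sqrt N\ip t{x'}.
\]
Given $G$, let $\Phi_q(x,x')$ solve the Parisi equation with $\Phi_1=\log\sum_\omega e^{\psi+\mathsf H}$:
\begin{equation}\label{eq:PDE}
\partial_q\Phi+\frac v2\big(\Delta_x\Phi+\zeta\|\nabla_x\Phi\|^2\big)+\frac{v\xi'}2\big(\Delta_{x'}\Phi+\zeta\|\nabla_{x'}\Phi\|^2\big)=0.
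\end{equation}
The substitution $\Phi_q(x,x')=-\kappa_v\|x\|^2/2+\tilde\Phi_q(\kappa_vx,x')-\frac{vn}2\int_q^1\kappa_v$ leads to an equation of the same type for $\tilde\Phi$, whose terminal datum has bounded derivatives of all orders. Standard theory (see \cite[Section 2]{BM26}) therefore gives a solution that is smooth in space and in the parameters, and
\begin{equation}\label{eq:grad}
\|\nabla_x\Phi\|\le\eta^{-1}\big(\max_\omega\|\tilde s\|+\|x\|\big),\qquad\|\nabla_{x'}\Phi\|\le\sqrt N.
\end{equation}
Writing $\Phi_0$ for $\Phi_0(0,0)$, define
\[
\mathscr P(\p,\psi)\equiv\E\Phi_0-\frac{vN}2\int\zeta\,d(q\xi).
\]

Consider a $\tau$-system and a square integrable progressive drift $b$. Put
\[
(W^b,Y^b)\equiv(W,Y)+\int_0^\cdot b,\qquad X\equiv\sqrt vW^b,\qquad X'\equiv\int_0^\cdot\sqrt{v\xi'}\,dY^b,
\]
and
\begin{gather*}
b^*_q\equiv\zeta\big(\sqrt v\,\nabla_x\Phi_q,\sqrt{v\xi'}\,\nabla_{x'}\Phi_q\big)(X_q,X'_q),\qquad\nu^*\equiv e^{\psi+\mathsf H-\Phi_1}\big|_{(X_1,X_1')},\\
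\mathsf I_\p(b)\equiv-\log\nu_1(\omega)+\mathsf H(\omega;X_1,X_1')-\int\frac{\|b\|^2}{2\zeta}dq-\frac{vN}2\int\zeta\,d(q\xi).
\end{gather*}
It\^o's formula for $\Phi_q(X_q,X'_q)$ gives the pathwise identity
\begin{align}\label{eq:ito}
\mathsf I_\p(b)+\psi(\omega)={}&\mathscr P(\p,\psi)+(\Phi_0-\E\Phi_0)+\int\zeta^{-1}\ip{b^*}{d(W,Y)}\nonumber\\
&-\int\frac{\|b-b^*\|^2}{2\zeta}dq-\log\frac{\nu_1(\omega)}{\nu^*(\omega)}.
\end{align}

The \emph{Gibbs system} of $(\p,\psi)$ has the filtration generated by $(G,W,Y)$, the drift $b=b^*$, the conditional law $\nu_1=\nu^*$, and the predictions $U_q=\E_qU$ and $m_q\equiv\E_qt$. We write $(W^*,Y^*)$ for its drifted paths, and $u\equiv(\tilde s-X_1)/\eta$, $u_q\equiv\E_qu$.

Let $\nabla$ be the gradient in one of the variables $x$, $x'$, $\sqrt\tau G$. Then $\sigma\equiv\nabla\mathsf H$ equals $u$, $\sqrt Nt$, $u\otimes t$ respectively. Differentiate \eqref{eq:PDE} once and twice, and apply It\^o's formula in the Gibbs system. This gives $\nabla\Phi_q=\sigma_q\equiv\E_q\sigma$ and
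\begin{equation}\label{eq:hess}
\nabla^2\Phi_q+\zeta(q)\sigma_q^{\otimes2}=\E_q\Big[\nabla^2\mathsf H+\sigma^{\otimes2}-\int_{(q,1]}\sigma_r^{\otimes2}\,\mu(dr)\Big].
\end{equation}
By \eqref{eq:grad} and Gronwall's inequality, $\|u\|$, $\sup_q\|u_q\|$ and $\sup_q\|W^*_q\|$ have $L^8$ norms at most $C_0\sqrt N$. The Gaussian Poincar\'e inequality then gives $\operatorname{Var}\Phi_0\le C_0N$. These bounds do not depend on $\psi$. We also have
\begin{equation}\label{eq:Uu}
U=\eta u+v\int\zeta u_r\,dr,\qquad U_q=\frac{u_q}{\kappa_v(q)}+v\int_0^q\zeta u_r\,dr.
\end{equation}

\begin{lemma}\label{lem:verify}
Consider a $\tau$-system and a variable $\chi\ge0$ with $\E\chi=1$. Then
\[
\E[L+\psi(\omega)]\le\mathscr P(\p,\psi),\qquad\E[\chi(L+\psi(\omega))]\le\mathscr P(\p,\psi)+C\sqrt{N\E\chi^2}.
\]
For the Gibbs system of $(\p,\psi)$, the first inequality is an equality, and $\E[\chi(L+\psi(\omega))]\ge\mathscr P(\p,\psi)-C\sqrt{N\E\chi^2}$.
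\end{lemma}

\begin{proof}
Define $\hat u$ by the linear equation $\hat u_q/\kappa_v(q)+v\int_0^q\zeta\hat u=\hat U_q$, and take $b=\zeta(\sqrt v\hat u,\sqrt{vN\xi'}\,\hat m)$. The residual $\mathsf r_q\equiv U-v\int_0^q\zeta\hat u$ satisfies $\mathsf r_1=\tilde s-X_1$ and
\[
\frac d{dq}\big(\kappa_v\|\mathsf r_q\|^2\big)+v\zeta\|\hat u_q\|^2=\kappa_v'\|U-\hat U_q\|^2.
\]
Moreover $2\ip t{\hat m}-\|\hat m\|^2=1-\|t-\hat m\|^2$ and $\int\zeta\,d(q\xi)=\int(\ell+q\zeta)\,d\xi$. Together these give $L=\mathsf I_\p(b)$. For the Gibbs system, \eqref{eq:Uu} shows that $b=b^*$. Taking expectations in \eqref{eq:ito} proves the first inequality and the case of equality.

For the second inequality, project $\hat U_q$ onto the ball of radius $\max_\omega\|\tilde s\|+2\sqrt N$. This does not decrease $L$ unless $\|W_1\|>2\sqrt N$, and the loss on that event is exponentially small in $L^2$. After the projection, \eqref{eq:grad} bounds the $L^2$ norm of the stochastic integral in \eqref{eq:ito} by $C\sqrt N$. Also $\Prob(\log(\nu^*/\nu_1)(\omega)>x)\le e^{-x}$. The Cauchy--Schwarz inequality finishes the proof. In the Gibbs system the last two terms of \eqref{eq:ito} vanish, so the lower bound holds as well.
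\end{proof}

\subsection{Prescribing the law of the spin}
For a probability measure $\pi$ on $\Omega$, let
\[
J(\p;\pi)\equiv\min_\psi\{\mathscr P(\p,\psi)-\pi(\psi)\},
\]
where $\psi$ is finite on the support of $\pi$ and equals $-\infty$ elsewhere.

\begin{lemma}\label{lem:J}
The minimizer is unique up to an additive constant. In its Gibbs system, denoted by $\mathsf G(\p,\pi)$, we have $\omega\sim\pi$. The value $J(\p;\pi)$ is the maximum of $\E L$ over $\tau$-systems with $\omega\sim\pi$, and is attained at $\mathsf G(\p,\pi)$.

If the predictions of a system are conditional expectations and $v>0$, then $\E L$ is strictly convex in $\kappa$. Consequently so is $J$.
\end{lemma}

\begin{proof}
We have $\mathscr P(\p,\psi+a)=\mathscr P(\p,\psi)+a$, and $\mathscr P(\p,\psi)-\max\psi$ is bounded below. So a minimizer exists. The gradient of $\mathscr P$ in $\psi$ is the law of $\omega$ in the Gibbs system, so this law is $\pi$. The statement on the maximum follows from Lemma \ref{lem:verify}. If $\psi'$ is another minimizer, the Gibbs system of $\psi$ attains equality in Lemma \ref{lem:verify} for $\psi'$. By \eqref{eq:ito} the two measures $\nu^*$ coincide, so $\psi-\psi'$ is constant.

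For conditional expectations, the two terms of \eqref{eq:L} that contain $U$ have mean $-\frac12\int\kappa_v\,dE_U$. This is convex in $\kappa$, because $\kappa_v$ is a concave function of $\kappa$. Since $\kappa^2\ell=\kappa-\eta\kappa^2$ and $\kappa^2\zeta=\kappa'$, the other terms are affine in $\kappa$, apart from $\frac{vN\eta}2\int\alpha^2\kappa^2$.
\end{proof}

By uniqueness of the minimizer, $J$ is continuously differentiable in $(\kappa,\alpha)$, and jointly in $\p$ for $0<\tau<v_0$. Its derivatives are those of $\mathscr P$ at the optimal $\psi$. All of this remains true for $\kappa$ in a neighborhood of $\mathscr K$ in its affine hull.

In the system $\mathsf G(\p,\pi)$, put
\begin{gather*}
\gamma(q)\equiv\E\|m_q\|^2,\qquad\rho(q)\equiv N^{-1}\E\|u_q\|^2,\qquad\Gamma(q)\equiv N^{-1}\E\|\E_q[u\otimes t]\|^2,\\
S(q)\equiv\int_{(q,1]}(\gamma(r)-r)\,\mu(dr).
\end{gather*}
The functions $\gamma$ and $\rho$ are continuous and non-decreasing. Also $\gamma,|S|\le1$ and $\rho,\Gamma\le C_0$.

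\begin{lemma}\label{lem:deriv}
A variation of $(\kappa,\alpha)$ that changes $\zeta$ by $\dot\zeta$ and $\xi'$ by $\dot\xi'$ changes $J$ by
\begin{equation}\label{eq:dJ}
\frac{vN}2\int\Big[\dot\zeta\cdot\big(\rho-\xi+(\gamma-q)\xi'\big)-\dot\xi'S\Big]dq.
\end{equation}
Moreover,
\begin{equation}\label{eq:dtau}
\partial_\tau J=-\frac N2\int(\gamma-q)(\rho-\xi)\,d\mu-\frac N2\int(\Gamma-\gamma\rho)\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:PDE} in a parameter and use the Feynman--Kac formula. The variation $\dot\zeta$ contributes $\frac{vN}2\int\dot\zeta(\rho+\gamma\xi')$ to $\E\Phi_0$. A unit change of the variance rate of $X$ or $X'$ at time $q$ contributes $\frac12\E[\tr\nabla^2\Phi_q+\zeta\|\sigma_q\|^2]$. By \eqref{eq:hess}, this is respectively
\[
\frac12\Big[\E\|u\|^2-\frac n\eta-N\int_{(q,1]}\rho\,d\mu\Big]\qquad\text{and}\qquad\frac N2\Big[1-\int_{(q,1]}\gamma\,d\mu\Big].
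\]
A unit change of the variance of $\sqrt\tau G$ contributes $\frac12\E\tr\nabla^2\Phi_0=\frac12[\E\|u\|^2-n/\eta-N\int\Gamma\,d\mu]$. It remains to add the derivative of the last term of $\mathscr P$, using $\ell+q\zeta=1-\int_{(q,1]}r\,\mu(dr)$ and $\int\zeta\,d(q\xi)=\xi(1)-\int q\xi\,d\mu$. In \eqref{eq:dtau} the terms $\E\|u\|^2-n/\eta$ cancel, because $\tau+v$ is constant.
\end{proof}

\subsection{Pure laws}
An \emph{observable} of a Gibbs system is a variable of one of the forms
\[
O=\ip t{Y^*_r},\qquad O=\|c_1s+c_2Gt+c_3W_1^*+c_4W_r^*\|,\qquad r\in[0,1],\ |c_i|\le1.
\]

\begin{lemma}\label{lem:logconcave}
In every Gibbs system and for every observable, $\E[e^{a(O-\E[O|\omega])}\,|\,\omega]\le e^{C_0a^2}$ for all $a\in\R$.
\end{lemma}

\begin{proof}
By \eqref{eq:PDE}, the Girsanov density of the drifted paths is $\exp(\int\zeta\,d\Phi_q)=\exp(\Phi_1-\int\Phi_q\,d\mu)$. So, given $\omega$, the triple $(G,W^*,Y^*)$ has a density proportional to
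\[
\exp\Big(\mathsf H(\omega;X_1,X_1')-\int\Phi_q(X_q,X_q')\,\mu(dq)\Big)
\]
with respect to the standard Gaussian law. We bound the Hessian of the full potential from below.

By \eqref{eq:ito} on $[q,1]$, $\Phi_q(x,x')$ is the maximal mean of $-\log\nu_1+\psi+\mathsf H-\int_q^1\|b\|^2/2\zeta$ over drifts and conditional laws of $\omega$. Perturb $(G,x,x')$ in a direction $(\dot G,\dot x,\dot x')$. At the same time, subtract $\sqrt v\zeta(r)\kappa_v(q)\dot x$ from the first component of the optimal drift at each time $r\ge q$. The mean payoff is then a quadratic polynomial in the perturbation that touches $\Phi_q$ from below. Its second derivative gives
\[
\nabla^2\Phi_q[\dot G,\dot x,\dot x']\ge-\kappa_v(q)\|\dot x\|^2-\frac{2\sqrt\tau}\eta\|\dot x\|\|\dot G\|-\frac\tau\eta\|\dot G\|^2.
\]

Now let $(\dot W,\dot Y)$ be a Cameron--Martin direction, with norm $\|\dot W\|_H^2=\int\|\dot W'\|^2$. Integration by parts, using $(1/\kappa_v)''=-v\zeta'$ and $\zeta(1)=1$, gives the identity
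\[
\|\dot W\|_H^2+\frac v\eta\|\dot W_1\|^2-v\int\kappa_v\|\dot W_q\|^2\mu(dq)=\int\kappa_v^{-2}\|(\kappa_v\dot W)'\|^2dq.
\]
The right side is at least $\frac{\eta^2}4\|\dot W\|_H^2$. Indeed, $\dot W'=\kappa_v^{-1}(\kappa_v\dot W)'-v\zeta\kappa_v\dot W$, and $\sup_q\|\kappa_v\dot W\|\le\eta^{-1}\|\kappa_v^{-1}(\kappa_v\dot W)'\|_{L^2}$.

Hence the Hessian of the potential in the direction $(\dot G,\dot W,\dot Y)$ is at least
\[
\Big(1-\frac\tau\eta\Big)\|\dot G\|^2+\frac{\eta^2}4\|\dot W\|_H^2+\|\dot Y\|_H^2-\frac{4\sqrt\tau}\eta\|\dot G\|\|\dot W\|_H.
\]
As $\tau\le\eta^4/256$, this is at least $\frac{\eta^2}8(\|\dot G\|^2+\|\dot W\|_H^2+\|\dot Y\|_H^2)$. Given $\omega$, observables are $3$-Lipschitz in this norm. Apply Lemma \ref{lem:BE} to piecewise linear paths, with $G$ and the paths restricted to a large ball in the supremum norm. Then refine the partition and let the radius grow.
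\end{proof}

Given a sequence $\epsilon_N\to0$, call $\pi$ \emph{pure} if $\dev O\le\epsilon_N\sqrt N$ for every observable of every system $\mathsf G(\p,\pi)$. From now on $\epsilon_N$ is the sequence provided by the next result.

\begin{proposition}\label{prop:pure}
There is a sequence $\epsilon_N\to0$ with the following property. For large $N$ and every $\pi$, there are disjoint subsets of $\Omega$, each of mass at least $1/\log N$ and of total mass at least $1-\epsilon_N$, on each of which the conditional law of $\pi$ is pure.
\end{proposition}

\begin{proof}
Fix $\delta>0$. Take finite $\delta$-nets of the parameters $\p$, in the coordinates $(\sqrt\tau,\sqrt v,\kappa,\alpha)$, and of the indices $(r,c_1,\dots,c_4)$ of the observables. For each pair $(\p,O)$ in the nets, consider the function $N^{-1/2}\E[O|\omega]$ computed in $\mathsf G(\p,\pi)$. Its $L^1(\pi)$ norm is at most $C$. Partition $\Omega$ according to the values of these functions, rounded to multiples of $\delta$. By Markov's inequality, cells of mass at least $c_\delta>0$ cover mass at least $1-\delta$. Let $\pi'$ be the conditional law on such a cell.

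Let $\p'$ be arbitrary, $\p$ a nearest point of the net, and $\psi$ the minimizer for $(\p,\pi)$. Let $Q$ and $Q'$ be the laws of $(G,W^*,Y^*,\omega)$ in $\mathsf G(\p,\pi)$ and $\mathsf G(\p',\pi')$. Apply \eqref{eq:ito}, for $(\p,\psi)$, to the system $\mathsf G(\p',\pi')$ with its own drift $b'$. Since $\zeta\le1$, Girsanov's theorem gives
\[
\KL(Q'\|Q)\le\mathscr P(\p,\psi)-\pi'(\psi)-\E\,\mathsf I_\p(b').
\]
The moment bounds show that changing the parameter in $\mathsf I$ from $\p$ to $\p'$ changes its mean by at most $C\delta N$, in any Gibbs system with its own drift. Using this twice,
\[
\E\,\mathsf I_\p(b')\ge J(\p';\pi')-C\delta N\ge J(\p;\pi')-2C\delta N.
\]
Next apply Lemma \ref{lem:verify} to $\mathsf G(\p,\pi)$, with $\chi$ the normalized indicator of the cell. Use the lower bound for $\psi$, and the upper bound for the minimizer associated with $(\p,\pi')$. This gives
\[
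\mathscr P(\p,\psi)-\pi'(\psi)\le\E[\chi L]+C\sqrt{N/c_\delta}\le J(\p;\pi')+2C\sqrt{N/c_\delta}.
\]
So $\KL(Q'\|Q)\le C\delta N$ for large $N$.

Lemma \ref{lem:logconcave} and the entropy inequality now give $\E_{Q'}|O-\E_Q[O|\omega]|\le C\sqrt{\delta N}$. For $O$ in the net, $\E_Q[O|\omega]$ varies by at most $\delta\sqrt N$ on the cell. Any other observable is within $C\sqrt{\delta N}$ of one in the net, in $L^1(Q')$. Hence $\dev O\le C\sqrt{\delta N}$ under $Q'$ for all $O$. Let $\delta\to0$ slowly with $N$.
\end{proof}

\begin{lemma}\label{lem:conc}
Fix $v_*>0$. Uniformly over pure $\pi$ and parameters $\p$ with $v\ge v_*$, the system $\mathsf G(\p,\pi)$ satisfies $\int|\Gamma-\gamma\rho|\,dq=o(1)$ and
\[
\dev\|U\|^2+\sqrt N\sup_r\dev\ip t{Y_r}+\int\big(\dev\|U-U_q\|^2+N\dev\|t-m_q\|^2\big)dq=o(N).
\]
\end{lemma}

\begin{proof}
Constants may depend on $v_*$. Let $(\sigma,\Xi,a)$ be either $(u,W^*,\sqrt v)$ or $(\sqrt Nt,Y^*,\sqrt{v\xi'})$, and let $\nabla$ be the corresponding gradient. In both cases $c\le a\le C$.

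\emph{Step 1: conditional covariances are small.} By \eqref{eq:hess} and Jensen's inequality, $\zeta(q)\Cov_q(\sigma)\preceq\nabla^2\Phi_q-\nabla^2\mathsf H$. The diffusion matrix of the martingale $\sigma_q$ contains the block $a\nabla^2\Phi_q$. So $\int a^2\E\|\nabla^2\Phi_q\|^2dq\le\E\|\sigma\|^2\le CN$. Also $\|\nabla^2\mathsf H\|^2\le n/\eta^2$. Therefore
\begin{equation}\label{eq:cov}
\int\E\|\Cov_q(\sigma)\|_{\mathrm{op}}^2\,dq\le CN.
\end{equation}

\emph{Step 2: $\|\sigma_r\|^2$ concentrates.} Purity, polarization and the moment bounds give $\dev\|\sigma\|^2=o(N)$ and $\sup_r\dev\ip\sigma{\Xi_r}=o(N)$. Put $\Lambda_r\equiv\E_r\int_{(r,1]}\|\sigma_q\|^2\mu(dq)$. It\^o's product rule and \eqref{eq:hess} give, for $r\le1-\delta$,
\[
\E_r\ip\sigma{\Xi_{r+\delta}-\Xi_r}=\int_r^{r+\delta}a(q)\,\E_r\big[\tr\nabla^2\mathsf H+\|\sigma\|^2-\Lambda_q\big]dq.
\]
Here $\tr\nabla^2\mathsf H$ is deterministic, and $\E|\Lambda_r-\E_r\Lambda_q|\le C\delta N$ by \eqref{eq:zeta}. Conditioning does not increase $\dev$. So $\dev\Lambda_r\le C\delta N+o(N)/\delta$. The same bound is trivial for $r>1-\delta$. Since $\delta$ is arbitrary, $\sup_r\dev\Lambda_r=o(N)$.

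The variable $\Lambda_r-\E_r\Lambda_{r+\delta}$ exceeds $\mu((r,r+\delta])\|\sigma_r\|^2$, because $\|\sigma_q\|^2$ is a submartingale. The excess has mean at most $\mu((r,r+\delta])(\E\|\sigma_{r+\delta}\|^2-\E\|\sigma_r\|^2)$. As $\mu((r,r+\delta])\ge c\delta$,
\[
\dev\|\sigma_r\|^2\le2\big(\E\|\sigma_{r+\delta}\|^2-\E\|\sigma_r\|^2\big)+o(N)/\delta.
\]
Integrating in $r$ and letting $\delta\to0$ gives $\int\dev\|\sigma_r\|^2dr=o(N)$.

\emph{Step 3.} If $\sigma'$ is $\sigma$, or $\sigma_r$ with $r\ge q$, then $\E_q\ip{\sigma'-\sigma_q}{\sigma_q}^2\le\|\Cov_q(\sigma)\|_{\mathrm{op}}\|\sigma_q\|^2$. With \eqref{eq:cov} and Step 2, this gives $\int\sup_{\sigma'}\dev\ip{\sigma'}{\sigma_q}\,dq=o(N)$. The second claim follows by expanding the squares, using \eqref{eq:Uu} and
\[
\ip t{Y_r}=\ip t{Y_r^*}-\int_0^r\zeta\sqrt{vN\xi'}\ip t{m_q}\,dq.
\]
Finally, $\|\E_q[u\otimes t]-u_q\otimes m_q\|^2\le\|\Cov_q(t)\|_{\mathrm{op}}\E_q\|u\|^2$. So, in $L^1(dq)$, $N\Gamma=\E[\|u_q\|^2\|m_q\|^2]+o(N)=N\gamma\rho+o(N)$.
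\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:interp}

Put $\mathsf M_\pi(\tau)\equiv\max_{\alpha\in\mathscr A}\min_{\kappa\in\mathscr K}J(\tau,\kappa,\alpha;\pi)$. We first pass from systems to pure laws and back. We then show that $\mathsf M_\pi$ is nearly constant.

\begin{proposition}\label{prop:select}
Consider a $\tau$-system and $0\le\chi\le5$, with $\E\chi=1$ and $\E[\chi\mathsf L]\ge-CN$. Then there is a pure $\pi$ with $\mathsf M_\pi(\tau)\ge\E[\chi\mathsf L]-o(N)$.
\end{proposition}

\begin{proof}
The positive part of $\max_{\kappa,\alpha}L$, and the Lipschitz constant of $L$ in $\alpha$, have $L^2$ norms at most $CN$. Fix $\delta>0$ and a finite $\delta$-net of $\mathscr A$. Let $\hat\alpha$ be a point of the net nearest to a maximizer in the definition of $\mathsf L$. Then $\E[\chi\min_\kappa L(\kappa,\hat\alpha)]\ge\E[\chi\mathsf L]-C\delta N$.

Work under the probability $\chi\Prob$. Discard the least likely values of $\hat\alpha$, of total probability at most $\delta$, so that each remaining value has probability at least $c_\delta$. Given each remaining value, apply Proposition \ref{prop:pure} to the conditional law of $\omega$. We obtain disjoint events of total probability at least $1-\delta-\epsilon_N$. Each has probability at least $c_\delta/\log N$. On each, $\hat\alpha$ is constant and the law of $\omega$ is pure.

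By the Cauchy--Schwarz inequality, on one of these events the conditional mean of $\min_\kappa L(\kappa,\hat\alpha)$ is at least $\E[\chi\mathsf L]-C\sqrt\delta N-o(N)$. Let $\pi$ be the law of $\omega$ on this event. For every $\kappa$, Lemma \ref{lem:verify} bounds that conditional mean by $J(\tau,\kappa,\hat\alpha;\pi)+C\sqrt{N\log N/c_\delta}$. Since $\delta$ is arbitrary, the claim follows.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $\pi$ be pure, let $\tau\in\{0,\tau_1\}$, and let $(\kappa^*,\alpha^*)$ attain $\mathsf M_\pi(\tau)$. In the system $\mathsf G((\tau,\kappa^*,\alpha^*),\pi)$,
\[
\min_{\kappa\in\mathscr K}\E L(\kappa,\alpha^*)=\mathsf M_\pi(\tau),\qquad\E\mathsf L\ge\mathsf M_\pi(\tau)-o(N).
\]
\end{proposition}

\begin{proof}
If $v=0$, then $L$ does not depend on $(\kappa,\alpha)$. Otherwise $v\ge\tau_1$. By Lemma \ref{lem:J}, the convex function $\kappa\mapsto\E L(\kappa,\alpha^*)$ lies below $J$ in a full neighborhood of $\kappa^*$ in the affine hull, and touches it at $\kappa^*$. So the two functions have the same gradient at $\kappa^*$. The first order condition for $J$ therefore shows that $\kappa^*$ minimizes $\E L(\cdot,\alpha^*)$ over $\mathscr K$.

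The term $-\log\nu_1(\omega)$ does not depend on $\kappa$. The other terms of \eqref{eq:L} differ from their means by $o(N)$ in $L^1$, even after taking the supremum over $\kappa$. This follows from Lemma \ref{lem:conc}, after an integration by parts in the stochastic integral. The second claim follows.
\end{proof}

\begin{proposition}\label{prop:const}
For every pure $\pi$,
\[
|\mathsf M_\pi(\tau_1)-\mathsf M_\pi(0)|\le N\int_{v_0-\tau_1}^{v_0}\Big(\frac{C_0}{\sqrt{kv}}+C_1\sqrt\theta\Big)dv+o(N).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:dtau}, $\mathsf M_\pi$ is $C_1N$-Lipschitz. For $0<\tau<\tau_1$ the minimizing $\kappa$ is unique, by Lemma \ref{lem:J}. So $\min_\kappa J$ is continuously differentiable in $(\tau,\alpha)$, with the derivatives of $J$ at the minimizer. For almost every $\tau$ we thus have $\mathsf M_\pi'(\tau)=\partial_\tau J$ at a max-min point $(\kappa,\alpha)$. At this point the first order conditions hold in both variables.

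By \eqref{eq:zeta} and Lemma \ref{lem:conc}, the last term of \eqref{eq:dtau} is at most $C_0\theta N+o(N)$ in absolute value, uniformly for $v\ge v_*$. The range $v<v_*$ contributes at most $C_1v_*N$, and $v_*$ is arbitrary. It therefore suffices to prove
\begin{equation}\label{eq:target}
-\frac{C_0}{\sqrt{kv}}\le\int(\gamma-q)(\rho-\xi)\,d\mu\le C_1\sqrt\theta.
\end{equation}

\emph{Step 1: the upper bound, from minimality in $\kappa$.} Put $e\equiv\rho-\xi+(\gamma-q)\xi'$. With $\alpha$ fixed, a variation $\phi$ of $\ell$ changes $\zeta$ by $-\phi'$ and $\xi'$ by $-2\kappa\xi'\phi$. By \eqref{eq:dJ}, it changes $J$ by $\frac{vN}2\mathsf D(\phi)$, where
\[
\mathsf D(\phi)\equiv\int\big(-\phi'e+2\kappa\xi'S\phi\big)dq.
\]
Since $\phi(1)=0$, we have $|\mathsf D(\phi)|\le C_1\|\phi'\|_{L^1}$. Moving $\kappa$ towards $\tilde\kappa$ corresponds to $\phi=(\tilde\ell-\ell)-\tilde\kappa(\tilde\ell-\ell)^2$. So $\mathsf D(\phi)\ge0$ for $\tilde\kappa\in\mathscr K$. By the net property, $\mathsf D(\phi)\ge-C_1\theta$ for every $\tilde\zeta\in\mathscr Z$. With $\delta\equiv\sqrt\theta$, it follows that
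\begin{equation}\label{eq:foc}
\mathsf D(\tilde\ell-\ell)\ge-C_1\theta\qquad\text{whenever }\|\tilde\zeta-\zeta\|_{L^1}\le\delta.
\end{equation}

Let $\tilde\zeta$ be the distribution function of the image of $\mu$ under $q\mapsto q_\delta\equiv q+\delta(\gamma(q)-q)$. Then
\[
\int(\tilde\zeta-\zeta)e\,dq=-\int\mu(dq)\int_q^{q_\delta}e(r)\,dr.
\]
If $\gamma(q)\ge q$ and $r\in[q,q_\delta]$, then $\gamma(r)\ge r$ and $\rho(r)\ge\rho(q)$. So $e(r)\ge\rho(q)-\xi(q)-C_1\delta$. If $\gamma(q)<q$ and $r\in[q_\delta,q]$, then in the same way $e(r)\le\rho(q)-\xi(q)+C_1\delta$. In both cases
\[
\int_q^{q_\delta}e\ge\delta(\gamma(q)-q)(\rho(q)-\xi(q))-C_1\delta^2.
\]
Next, $\tilde\ell(r)-\ell(r)=-\int(q_\delta\vee r-q\vee r)\,\mu(dq)$ differs from $-\delta S(r)$ by at most $\delta\mu([r-\delta,r+\delta])$. Hence $S(r)(\tilde\ell-\ell)(r)\le\delta\mu([r-\delta,r+\delta])$, and the integral of the right side is at most $2\delta^2$. Altogether,
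\[
\mathsf D(\tilde\ell-\ell)\le-\delta\int(\gamma-q)(\rho-\xi)\,d\mu+C_1\delta^2.
\]
Together with \eqref{eq:foc}, this is the upper bound in \eqref{eq:target}.

\emph{Step 2: the lower bound, from maximality in $\alpha$.} The set of squares of elements of $\mathscr A$ is convex. So \eqref{eq:dJ} gives
\begin{equation}\label{eq:foc2}
\int\kappa^2S\tilde\alpha^2\,dq\ge\int S\,d\xi\qquad\text{for all }\tilde\alpha\in\mathscr A.
\end{equation}
The choice $\tilde\alpha^2=1/k$ shows that $\int S\,d\xi\le C_0/k$.

By \eqref{eq:hess}, $N^{-1}\E\Delta_{x'}\Phi_q=\zeta(1-\gamma)+\int_{(q,1]}(1-\gamma)\,d\mu\ge-S(q)$. The It\^o isometry then gives
\[
-\sqrt{vN}\int S\,d\xi\le\E\Big\langle t,\int\sqrt{\xi'}\,dY\Big\rangle\le\sqrt{2\xi(1)\log|\Omega|}\le C_0\sqrt{kN}.
\]
Now take $\tilde\alpha^2=1/k+(k^2-1)\mathbf 1_{\mathcal I_i}$ in \eqref{eq:foc2}. We find that every $\mathcal I_i$ contains a point where $S\ge-\epsilon$, with $\epsilon\equiv C_0(kv)^{-1/2}$. Also $S(1)=0$.

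We claim that $S\ge-\epsilon-3/k$ everywhere. Suppose that $r\ge1/k$ and $\gamma(r)\le r$. Choose $r_1\in[r-2/k,r]$ with $S(r_1)\ge-\epsilon$. On $(r_1,r]$ we have $\gamma(q)-q\le2/k$, so $S(r)\ge S(r_1)-2/k$. In the remaining cases choose $r_2\in[r,r+2/k]$ with $S(r_2)\ge-\epsilon$. On $(r,r_2]$ we have $\gamma(q)-q\ge-3/k$, so $S(r)\ge S(r_2)-3/k$. This proves the claim.

Since $\gamma(0)\ge0$, Fubini's theorem gives
\[
\int(\gamma-q)(\rho-\xi)\,d\mu\ge\rho(0)S(0)+\int S\,d\rho-\int S\,d\xi\ge-\rho(1)\Big(\epsilon+\frac3k\Big)-\frac{C_0}k.
\]
As $\rho(1)\le C_0$, this is the lower bound in \eqref{eq:target}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A system with constant $\omega$ and zero predictions shows that $V_v(s)\ge-C(N+\max_\omega\|s\|^2)$. Also $V_v(s)\le CN$. Both bounds hold for any $s:\Omega\to\R^n$. Let $\mathsf{err}(v_0)$ be the bound in Proposition \ref{prop:const}. We claim that
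\begin{equation}\label{eq:step}
\big|V_{v_0}(s)-\E V_{v_0-\tau_1}(s-\sqrt{\tau_1}Gt)\big|\le\mathsf{err}(v_0)+o(N).
\end{equation}

Take a nearly optimal system for $V_{v_0}(s)$, and add an independent $G$ to $\F_0$. Apply Proposition \ref{prop:select} at $\tau=0$, then Proposition \ref{prop:const}, then Proposition \ref{prop:realize} at $\tau=\tau_1$. This produces a $\tau_1$-system with $\E\mathsf L\ge V_{v_0}(s)-\mathsf{err}(v_0)-o(N)$. Conditionally on $G$, it is a system for $\tilde s$. So $\E[\mathsf L|G]\le V_{v_0-\tau_1}(\tilde s)$, which proves one half of \eqref{eq:step}.

For the other half, $V_{v_0-\tau_1}$ is a supremum of continuous functions of $s$, hence of countably many of them. By monotone convergence, finitely many pairs of a system and a density attain $\E V_{v_0-\tau_1}(\tilde s)$ up to $1$, if the pair is selected according to the value of $G$. This selection defines a $\tau_1$-system with a density $\chi\le5$. Now apply the three propositions in the opposite direction, from $\tau=\tau_1$ to $\tau=0$.

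Write $G=\sqrt{\tau_1}(G^1+\dots+G^M)$ with independent standard Gaussian matrices $G^j$. Outside an event of probability at most $Me^{-N}$, all the vectors $s-\sqrt{\tau_1}(G^1+\dots+G^j)t$ have norm at most $C_0\sqrt N$. The exceptional event is negligible by the bounds on $V_v$. So we may apply \eqref{eq:step} conditionally $M$ times, with a larger $R$. Summing the errors,
\[
|V_1(s)-\E V_0(s-Gt)|\le(C_0k^{-1/2}+C_1\theta^{1/2})N+o(N).
\]
At $v=0$, and with $s-Gt$ in place of $s$, we have $L=\log\mathsf Z+\log(\nu^*/\nu_1)(\omega)$. Here $\nu^*$ is the Gibbs measure associated with $\mathsf Z$. Hence $\log\mathsf Z\le V_0(s-Gt)\le\log\mathsf Z+5$.
\end{proof}

\section{Proofs of Theorems \ref{thm:dist} and \ref{thm:lip}}\label{sec:main}

\subsection{Reduction to the finite model}
In this section $K$ denotes constants depending only on the number $R$ in Theorem \ref{thm:dist}. Fix a small $\eta$ and let $\delta\equiv\eta^4$. Let $\Omega$ be the product of a minimal $\delta$-net of $T$ and a minimal $\delta\sqrt N$-net of $A$, with $t$ and $s$ the two coordinates. Then $\log|\Omega|\le KN\log(1/\eta)$, and by \eqref{eq:dudley},
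\begin{equation}\label{eq:zero}
\big|\E\dist^2(GT,A)+2\eta\E\log\mathsf Z\big|\le K\eta\log(1/\eta)N.
\end{equation}
Choose $k$ large, and then $\theta$ small, so that every term of the form $C_0k^{-1/2}$ or $C_1\theta^{1/2}$ below is at most $1$. We show that, for large $N$,
\begin{equation}\label{eq:goal}
|\Delta(T,A)+2\eta\E\log\mathsf Z|\le K\eta\log(1/\eta)N.
\end{equation}
Since $\eta$ is arbitrary, \eqref{eq:zero} and \eqref{eq:goal} prove Theorem \ref{thm:dist}. We shall use that, for any finite measure $E$,
\begin{equation}\label{eq:parts}
\int\kappa\,dE=\kappa(0)|E|+\int\kappa'(q)E((q,1])\,dq.
\end{equation}

\subsection{From a system to profiles}
Apply Theorem \ref{thm:finite}, and Propositions \ref{prop:select} and \ref{prop:realize} with $v_0=1$ and $\tau=0$. We obtain $\alpha\in\mathscr A$ and a Gibbs system with a pure law such that
\begin{equation}\label{eq:up1}
\E L(\kappa,\alpha)\ge\E\log\mathsf Z-KN
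\end{equation}
for all $\kappa\in\mathscr K$. The left side is $C_1N$-Lipschitz in $\zeta\in L^1$. So \eqref{eq:up1} holds for all $\zeta\in\mathscr Z$, with the system kept fixed.

Let $\mathsf a(q)\equiv\E\ip t{Y_q}$. By \eqref{eq:hess} and the It\^o isometry, $0\le\mathsf a'\le C_1\sqrt N$. By concavity, $\ell(q)+\zeta(q)(q-\gamma)\ge\ell(\gamma)$. Hence
\begin{equation}\label{eq:up2}
\E L\le\log|\Omega|-\frac12\int\kappa\,dE_U+\int\Big[\sqrt N\kappa\alpha\mathsf a'-\frac N2\kappa^2\alpha^2\ell(\gamma(q))\Big]dq.
\end{equation}

Fix a small $\vartheta>0$. By Lemma \ref{lem:conc} we can choose $0=r_0<\dots<r_l=1$, with gaps in $[\vartheta,4\vartheta]$, such that $\dev\|U-U_{r_i}\|^2+N\dev\|t-m_{r_i}\|^2=o(N)$ for $0<i<l$. Let $h_i\equiv(Y_{r_i}-Y_{r_{i-1}})/\sqrt{r_i-r_{i-1}}$. With $\epsilon\to0$ slowly enough, put
\[
a_i\equiv(\E\ip{h_i}t-\epsilon\sqrt N)_+,\qquad\gamma_1\equiv0,\qquad\gamma_i\equiv(\gamma(r_{i-1})-\epsilon)_+\quad(i\ge2).
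\]
Then $D\equiv\sum_ia_i^2\delta_{\gamma_i}$ belongs to $\mathscr D(T)$. To see this, omit the indices with $a_i=0$, and use the prediction $m_{r_{i-1}}$ if $\gamma_i>0$ and $0$ otherwise.

Similarly, define $E$ by $|E|=E((q,1])=\E\|U\|^2+\epsilon N$ for $q<r_1$, and $E((q,1])=\E\|U-U_{r_i}\|^2+\epsilon N$ for $q\in[r_i,r_{i+1})$ with $i\ge1$. Then $E\in\mathscr E(A)$. By \eqref{eq:parts}, $\int\kappa\,dE\le\int\kappa\,dE_U+C_1\vartheta N+o(N)$.

The functions $\kappa\alpha$ and $\ell\circ\gamma$ have variation at most $C_1$. So, with $c_i\equiv(\kappa\alpha)(r_{i-1})\sqrt{r_i-r_{i-1}}$ and up to an error $C_1\vartheta N+o(N)$, the last integral in \eqref{eq:up2} is at most
\[
\sum_i\Big[\sqrt Nc_ia_i-\frac N2c_i^2\ell(\gamma_i)\Big]\le\frac12\int\frac{dD}\ell.
\]
Taking $\vartheta$ small, we conclude that
\begin{equation}\label{eq:up3}
\int\frac{dE}{\eta+\ell}-\int\frac{dD}\ell\le-2\E\log\mathsf Z+2\log|\Omega|+KN\qquad\text{for all }\zeta\in\mathscr Z.
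\end{equation}

Let $I_i$ be the conditional mutual information between $\omega$ and $h_i$ given $\F_{r_{i-1}}$. A law with mean $m$ has relative entropy at least $\|m\|^2/2$ with respect to the standard Gaussian. Hence
\[
a_i\le\E\big\langle\E[h_i|\F_{r_{i-1}},\omega],\,t-m_{r_{i-1}}\big\rangle\le\sqrt{2I_i(1-\gamma_i)}.
\]
Since $\sum_iI_i\le\log|\Omega|$, we get $\int dD/(1-q)\le2\log|\Omega|$.

Given $\lambda\in\mathscr L$, the function $\ell=\min(\eta\lambda,1-q)$ comes from some $\zeta\in\mathscr Z$. It satisfies $1/(1+\lambda)\le\eta/(\eta+\ell)$ and $\eta/\ell\le1/\lambda+\eta/(1-q)$. Multiplying \eqref{eq:up3} by $\eta$ gives
\[
\Delta(T,A)\le-2\eta\E\log\mathsf Z+4\eta\log|\Omega|+K\eta N.
\]
This is one half of \eqref{eq:goal}.

\subsection{From profiles to a system}
Choose $(D,E)$ within $1$ of the infimum in \eqref{eq:Delta}. The profiles $D=0$ and $E=KN\delta_1$ show that $\Delta(T,A)\le KN$. Remark \ref{rem:constant} and \eqref{eq:dudley} give $|D|\le KN$, and then $\lambda=1$ gives $|E|\le KN$. Realize the two profiles independently, with points $t^\circ\in T$ and $y\in A$. By projection we may assume that $\|\hat U_q\|^2\le|E|$.

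Let $D_i\equiv D(\mathcal I_i)$. If $D_i>0$, put $\tilde h_i\equiv D_i^{-1/2}\sum_{j:\gamma_j\in\mathcal I_i}a_jh_j$. Otherwise let $\tilde h_i$ be a new independent standard Gaussian vector. Let $Y$ have increment $\tilde h_i/\sqrt k$ over $\mathcal I_i$, filled in by independent Brownian bridges.

At time $q\in\mathcal I_i$, reveal the path of $Y$ up to time $q$, the filtration of $W$ up to time $q$, and $\F_{j_i}$, where $j_i\equiv\#\{j:\gamma_j<q_i\}$. Then $(W,Y)$ is a Brownian motion. On $\mathcal I_i$, put $\hat m_q\equiv m_{j_i+1}$ if $D_i>0$, and $\hat m_q\equiv0$ otherwise. Let $\omega=(t,s)$ consist of net points nearest to $t^\circ$ and $y$. This defines a system, and we take $v=1$.

Consider the event on which the following three conditions hold:
\begin{enumerate}
\item the inequalities of both parts of Definition \ref{def:profiles} are satisfied;
\item $\sum_i\ip{\tilde h_i}{t-t^\circ}^2\le K\delta N$;
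\item the inner products of $t$ and $t^\circ$ with the bridges and with the new Gaussian vectors are at most $\log N$ in absolute value.
\end{enumerate}
By \eqref{eq:dudley} and independence, this event has probability at least $1/5$ when $K$ and $N$ are large. We work on it from now on.

Given $\kappa\in\mathscr K$, put
\[
c_i\equiv\frac{\sqrt{D_i/N}}{\ell(q_i)+\eta^2},\qquad\alpha\equiv k^{-1/2}\vee\frac{\sqrt k\,c_i}{\kappa(q_i)}\quad\text{on }\mathcal I_i.
\]
Since $(\eta+\ell)/(\ell+\eta^2)\le1/\eta$, we have $\int\alpha^2\le K\eta^{-2}$. So $\alpha\in\mathscr A$ for large $k$, and $\int\alpha^2\kappa^2\le K\eta^{-4}$.

We bound the terms of \eqref{eq:L}. The first is non-negative. By \eqref{eq:parts}, the next two add up to at least $-\frac12\int\kappa\,dE-K\delta N/\eta$. Since $\ip{\tilde h_i}{t^\circ}\ge\sqrt{D_i}$ when $D_i>0$, and $\kappa$ is increasing,
\[
\sqrt N\Big\langle t,\int\kappa\alpha\,dY\Big\rangle\ge\sqrt N\sum_ic_i\sqrt{D_i}-K\sqrt\delta\,\eta^{-2}N-o(N).
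\]
On an interval with $D_i>0$, the square bracket in \eqref{eq:L} is at most $\ell(q_i)+1/k+5\delta$. On the other intervals it is at most $2$, and $\alpha^2=1/k$. So the last term of \eqref{eq:L} is at least
\[
-\frac N2\sum_ic_i^2\ell(q_i)-K\delta\eta^{-4}N-C_0k^{-1/2}N.
\]
Recalling that $\delta=\eta^4$, we obtain
\[
L(\kappa,\alpha)\ge-\frac12\int\frac{dE}{\eta+\ell}+\frac12\int\frac{dD}{\ell+\eta^2}-KN.
\]
The function $\lambda=\ell/\eta+\eta$ belongs to $\mathscr L$, and $\eta/(\eta+\ell)\le1/(1+\lambda)+\eta$. Therefore
\[
-2\eta\min_\kappa\max_\alpha L\le\Delta(T,A)+K\eta N.
\]

At $v=1$, $L$ is pathwise convex in $\kappa$. It is also concave in $\alpha$, because $\ell\ge(1-q)\zeta$ makes the square bracket non-negative. By Sion's theorem, $\min_\kappa\max_\alpha L=\mathsf L$. Taking $\chi$ to be the normalized indicator of our event gives $-2\eta V_1(s)\le\Delta(T,A)+K\eta N$. With Theorem \ref{thm:finite}, this proves the other half of \eqref{eq:goal}, and hence Theorem \ref{thm:dist}. \qed

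\subsection{Proof of Theorem \ref{thm:lip}}
On the event $GT\subset B_n(R_0\sqrt N)$, whose complement is negligible,
\[
\sup_{t\in T}F(Gt)=\sup_z\{z-\dist(GT,A_z)\}.
\]
Only levels $z$ within $R_0\sqrt N$ of $F(0)$ matter. Both $\dist(GT,A_z)$ and $\Delta(T,A_z)$ are non-decreasing in $z$. So on both sides of the claimed formula, we may restrict $z$ to a grid of mesh $\vartheta\sqrt N$ at a cost $\vartheta\sqrt N$. Apply Theorem \ref{thm:dist} and Gaussian concentration at the finitely many grid points, and let $\vartheta\to0$. \qed

\section{Remaining proofs for Section \ref{sec:app}}\label{sec:rest}

\subsection{Proof of Theorem \ref{thm:emp}}
Here $C$ depends only on $R$ and $f$. Fix $\epsilon\in(0,1/16]$ and let $f^\epsilon(x)\equiv\sup_y\{f(y)-(y-x)^2/2\epsilon\}$. For a large constant $R'$, let $A_z\equiv\{y\in B_n(R'\sqrt n):\sum_if(y_i)\ge z\}$. Outside a negligible event,
\[
\sup_{t\in T}\sum_if^\epsilon(\ip{Z_i}t)=\sup_z\Big\{z-\frac{\dist^2(GT,A_z)}{2\epsilon}\Big\}.
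\]
Argue as in the proof of Theorem \ref{thm:lip}, and replace $\lambda$ by $\lambda/\epsilon$ in \eqref{eq:Delta}. The mean of the left side is then $\Upsilon+o(n)$, where
\[
\Upsilon\equiv\sup_{D\in\mathscr D(T)}\ \sup_{z,\,E\in\mathscr E(A_z)}\ \inf_{\lambda\in\mathscr L}\Big\{z-\frac12\int\frac{dE}{\epsilon+\lambda}+\frac12\int\frac{dD}\lambda\Big\}.
\]
We have $|D|\le Cn$. Taking $\lambda=1$ shows that only profiles with $|E|\le Cn$ matter.

\emph{Upper bound.} Condition on the event in Definition \ref{def:profiles}(2), and apply Lemma \ref{lem:follmer}. We obtain a Brownian motion $W'$ such that $U'\equiv y-W_1'$ is within $2$ of $U$ in $L^2$. Conditional expectations minimize the mean square error. So the total mass and the tails of $E_{U'}$ exceed those of $E$ by at most $C\sqrt n$. Applying \eqref{eq:Pf} to each coordinate gives
\[
z-\frac12\int\frac{dE}{\epsilon+\lambda}\le n\mathsf P_f(\lambda+\epsilon)+C\sqrt n/\epsilon.
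\]

Next, split a scalar $U$ as $U^1+U^2$, where $U^1\equiv\int\frac\lambda{\lambda+\epsilon}\,dU_q$. The integral includes the initial value $U_0$ and the final jump $U-U_{1-}$. Then
\[
\int\frac{dE_U}{\lambda+\epsilon}=\int\frac{dE_{U^1}}\lambda+\frac{\E(U^2)^2}\epsilon.
\]
So $\mathsf P_f(\lambda+\epsilon)\le\mathsf P_{f^\epsilon}(\lambda)$, and $\Upsilon\le n\mathsf V_{f^\epsilon}(T)+o(n)$.

\emph{Lower bound.} Fix $D$, and let $\mathsf v(D)\equiv\inf_{\lambda\in\mathscr L}\{\mathsf P_f(\lambda)+\frac1{2n}\int dD/\lambda\}$. The set of pairs $(\E f(W_1+U),E_U)$ is convex, since we can toss a coin at time $0$.

Weighted harmonic means of positive concave functions are concave. So the pointwise closure of $\{1/(\epsilon+\lambda):\lambda\in\mathscr L\}$ is convex, and it is compact by Helly's theorem. For $\kappa$ in this closure and any $a>0$, the function $\min(1/\kappa,a)$ belongs to $\mathscr L$. Sion's theorem therefore gives a scalar $U$ such that
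\begin{equation}\label{eq:scalar}
\E f(W_1+U)-\frac12\int\frac{dE_U}{\epsilon+\lambda}+\frac1{2n}\int\frac{dD}{\epsilon+\lambda}\ge\mathsf v(D)-\epsilon\qquad\text{for all }\lambda\in\mathscr L.
\end{equation}
Since $\mathsf v(D)\ge\E f(W_1)$, the choice $\lambda=1/16$ shows that $\E U^2\le C$.

We may also assume that $\E U^4\le C_\epsilon$, at a further loss of $C\epsilon$ in \eqref{eq:scalar}. If $f$ is Lipschitz, clip $U$ at $\pm1/\epsilon$. This does not increase the total mass or the tails of $E_U$, and it changes $\E f(W_1+U)$ by at most $C\epsilon$. If $f=\pm y^2$, define $\beta$ by $\E[U_qW_q]=\int_0^q\beta$. Then $\beta^2dq\le dE_U$. Replace $U$ by $\int\beta\,dW$ plus the terminal value of an independent Gaussian martingale with variance measure $dE_U-\beta^2dq$. This changes neither $E_U$ nor $\E(W_1+U)^2$.

Split $[0,1)$ into at most $C/\epsilon^2$ half-open intervals, on each of which $E_U((q,1])$ varies by at most $\epsilon^2$. Take $n$ independent copies of $(W,U)$. On each interval, predict $U$ by its conditional expectation at the left endpoint. Chebyshev's inequality shows, for large $n$ and $R'$, that $A_z$ with $z=n(\E f(W_1+U)-\epsilon)$ has a cost profile whose total mass and tails exceed those of $nE_U$ by at most $2\epsilon^2n$. With \eqref{eq:scalar}, this gives $\Upsilon\ge n(\mathsf V_f(T)-C\epsilon)$.

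\emph{Conclusion.} We have $0\le f^\epsilon(x)-f(x)\le C\epsilon(1+x^2)$. So replacing $f$ by $f^\epsilon$ changes the left side of the theorem by at most $C\epsilon$. It also changes $\mathsf V_f(T)$ by at most $C\epsilon$. For Lipschitz $f$ this holds because $f^\epsilon\le f+C\epsilon$. For $f=\pm y^2$ it holds because $f^\epsilon=f/(1\mp2\epsilon)$, $\mathsf V_{af}=a\mathsf V_f$ for $a>0$, and $|\mathsf V_f(T)|\le C$. Let $n\to\infty$ and then $\epsilon\to0$. \qed

\subsection{Proof of Theorem \ref{thm:quad}}
Let $f=\pm y^2$, and let $\beta$ be as above. Then $\E(W_1+U)^2=1+2\int\beta+|E_U|$ and $dE_U\ge\beta^2dq$, with equality for $U=\int\beta\,dW$. Suppose that $\lambda(0)<1$ in the case of the upper sign. Then
\[
\mathsf P_f(\lambda/2)=\pm1+\int\sup_{\beta\in\R}\Big\{\pm2\beta-\Big(\frac1\lambda\mp1\Big)\beta^2\Big\}dq=\pm1+\int\frac{\lambda}{1\mp\lambda}\,dq.
\]
For the upper sign, $\mathsf P_f(\lambda/2)=\infty$ when $\lambda(0)>1$. The case $\lambda(0)=1$ does not lower the infimum, as one sees by replacing $\lambda$ with $(1-\vartheta)\lambda$. So Theorem \ref{thm:emp} gives (1).

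For (2), note that
\[
\sup_{t\in T}\big|\|G_nt\|^2-\|t\|^2\big|=\sup_{r>0}\ r^2\max_\pm\sup_{t\in T_r}\pm\big(\|G_nt\|^2-1\big).
\]
The inner suprema are monotone in $r$ and bounded by $1+\|G_n\|_{\mathrm{op}}^2$ in absolute value. By the Gaussian Poincar\'e inequality their variances are $O(1/n)$. Restrict $r$ to a fine grid and apply (1). Finally, $\mathsf Q_-\le\mathsf Q_+$, because $\lambda/(1+\lambda)\le\lambda/(1-\lambda)$ for $0<\lambda<1$. \qed

\end{document}
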